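# Almost fair representation by matchings in every bipartite graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aharoni, Alon, Berger, Chudnovsky, Kotlar, Loebl and Ziv conjectured that every partition of the edges of $K_{n,n}$ is represented almost fairly by a matching, and proved this for at most three parts. We prove it for any number of parts and for every bipartite graph: if the maximum degree is $\Delta$, some matching contains at least $\lfloor |E_i|/\Delta\rfloor-1$ edges of each part $E_i$. We also prove their under-representation conjecture and determine its optimal constant, and we reduce the best known error for colour-balanced perfect matchings from quadratic to linear in the number of colours.

## 1. Introduction

Graphs are finite and may have parallel edges. Let $G$ be a bipartite graph with maximum degree $\Delta\ge1$, and let $E_1,\dots,E_m$ partition its edge set $E$. By Kőnig's theorem, $\Delta$ is the least number of matchings covering $E$. Following [1], a matching $M$ represents $E_i$ *fairly* if $|M\cap E_i|\ge\lfloor |E_i|/\Delta\rfloor$, and *almost fairly* if
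$$|M\cap E_i|\ge\lfloor |E_i|/\Delta\rfloor-1 .$$

### Previous results

Aharoni et al. [1] proved that one matching represents all parts almost fairly if $G$ is a path, or if $G=K_{n,n}$ and $m\le3$. They conjectured this for $K_{n,n}$ and all $m$, and proposed arbitrary bipartite graphs as a more daring possibility. Alishahi and Meunier [3] strengthened the result for paths. When every part has size $2\Delta$, the statement follows from the Aharoni–Haxell theorem [2].

A stronger conjecture [1, Conjecture 1.9] asked that all parts but one be represented fairly. That is false, by the counterexample of Pokrovskiy and Sudakov [13] to Stein's conjecture; see also [8].

For $K_{n,n}$ and general $m$, the known errors independent of $n$ grow with $m$.

* Alon [5] obtained the error $(m-1)2^{(3m-2)/2}$.
* Othman and Berger [12] gave a better bound for $m=4$, and presented an earlier result of Berger, Lo and Seymour that the error is bounded in terms of $m$.
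* The best general bound I know is due to Hogan, Scott and Tsarev [11]. They find a perfect matching whose deviations from the fair shares total $O(m^2)$, both in $K_{n,n}$ and in $K_{2n}$.

Relatedly, Grandoni, Ravi, Singh and Zenklusen [10] round a point of the matching polytope under $m$ budget constraints with a loss of $O(m^2)$ edges. Sharper results for three colours appear in [6, 7].

### New results

A *fractional matching* is a vector $x\in\mathbb R_{\ge0}^E$ with $\sum_{e\ni v}x_e\le1$ at every vertex $v$. Write $x(A)=\sum_{e\in A}x_e$.

**Theorem 1.** *Let $x$ be a fractional matching in a bipartite graph, and let $E_1,\dots,E_m$ partition the edges. There is a matching $M$ with*
$$|M\cap E_i|\ge\lfloor x(E_i)\rfloor-1\quad(i<m),\qquad |M\cap E_m|\ge\lceil x(E_m)\rceil .$$
*In particular, taking $x\equiv1/\Delta$, every edge partition of every bipartite graph is represented almost fairly by a matching, and one prescribed part can be represented fairly.*

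In $K_{n,n}$ the matching extends to a perfect matching. The term $-1$ cannot be dropped: partition $K_{2,2}$ into its two perfect matchings. The floor cannot be dropped either, since [1, Remark 1.13] gives an example with $\Delta=2$ and parts of size $3$ in which no matching meets every part.

Theorem 1 follows from a rounding theorem. For $f:E\to\mathbb R$, write $f(A)=\sum_{e\in A}f(e)$ and $f(x)=\sum_e f(e)x_e$.

**Theorem 2.** *Let $x$ be a fractional matching in a bipartite graph, and let $f_1,\dots,f_m:E\to\mathbb R_{\ge0}$ satisfy $f_i(x)>0$. There is a random matching $M$ such that*

1. *$f_i(M)<f_i(x)$ for every $i$, with probability one;*
2. *$\Pr(e\in M)\le x_e$ for every edge $e$;*
3. *$\mathbb E|M|\ge x(E)-m$.*

The next result proves the under-representation conjecture [1, Conjecture 1.15]. That conjecture asks for some loss $c(m)$ depending only on $m$. It was suggested in [1] that $m/2$ might suffice; the optimal value is $m$.

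**Corollary 3.** *For any sets $E_1,\dots,E_m$ of edges in a bipartite graph of maximum degree $\Delta$, there is a matching $M$ with*
$$|M|\ge |E|/\Delta-m,\qquad |M\cap E_i|\le\lceil |E_i|/\Delta\rceil\quad\text{for all }i.$$
*For each $m$, the loss $m$ cannot be replaced by a smaller real number, even for simple graphs.*

An absolute error bound also holds beyond bipartite graphs. The following applies in particular to line graphs, and hence to matchings in arbitrary graphs.

**Corollary 4.** *Let $H$ be a claw-free graph, let $x$ be a convex combination of indicator vectors of independent sets, and let $V_1,\dots,V_m$ partition $V(H)$. Some independent set $S$ satisfies $|S\cap V_i|\ge x(V_i)-3$ for all $i$.*

Finally, we improve the corresponding $O(m^2)$ bounds of [11].

**Corollary 5.** *(a) If $h:E(K_{n,n})\to\mathbb R^m$ satisfies $\|h(e)\|_1\le1$ for all $e$, then some perfect matching $F$ satisfies $\|h(F)-h(E)/n\|_1\le4m$.*

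*(b) For every partition $E_1,\dots,E_m$ of $E(K_{2n})$, some perfect matching $F$ satisfies*
$$\sum_i\Bigl||F\cap E_i|-\frac{|E_i|}{2n-1}\Bigr|\le6m.$$

Almost fair representation, as defined in [1], is a lower bound on each $|M\cap E_i|$. I do not prove the two-sided version for perfect matchings stated in [5], which asks that $\bigl||F\cap E_i|-|E_i|/n\bigr|<2$ for all $i$.

### Method

As in Alon's necklace splitting theorem [4], we divide about $px_e$ copies of each edge $e$ among $p$ "thieves", where $p$ is prime. Section 3 encodes the divisions in a chain complex, with a weight measuring how far the shares are from perfect matchings.

Section 4 contains the main step. It shows that restricting to weight at most $2s$ does not change the homology in degrees below $s-O(|E|)$. The error is independent of $p$, so it disappears when we average over the thieves and let $p\to\infty$.

Section 5 concludes with a chain-level version of Dold's theorem [9], in the style of Ziegler [15]. Labelling a set by the parts it over-represents is an idea from [1, Section 3].

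## 2. Deductions from Theorem 2

**Proof of Theorem 1.** For each $i<m$, decrease $x$ on $E_i$ until its total there is the integer $t_i=\lfloor x(E_i)\rfloor$. Let $I=\{i<m:t_i\ge1\}$. Apply Theorem 2 to the indicator functions of the sets $E_i$ with $i\in I$, and put
$$\ell_i=x(E_i)-\mathbb E|M\cap E_i|\qquad(1\le i\le m).$$
By (2), every $\ell_i\ge0$. By (1), for $i\in I$ we always have $|M\cap E_i|\le t_i-1$, so $\ell_i\ge1$. By (3), $\sum_i\ell_i\le|I|$.

Hence $\ell_i=1$ for $i\in I$, and $\ell_m=0$. Thus $|M\cap E_i|=t_i-1$ for all $i\in I$ with probability one, and $|M\cap E_m|\ge x(E_m)$ with positive probability. ∎

**Proof of Corollary 3.** Apply Theorem 2 to $x\equiv1/\Delta$ and the indicators of the nonempty sets $E_i$. Take an outcome of at least the expected size.

For sharpness, let $q\ge2$ and take $q$ disjoint copies of $K_{q,q}$. Delete an edge $u_tv_t$ from the $t$-th copy, and add the edges $v_tu_{t+1}$ for $t<q$. This graph is bipartite, with maximum degree $q$, $2q^2$ vertices and $q^3-1$ edges. Each added edge is a bridge with an even number of vertices on each side, so it lies in no perfect matching.

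Let $E'$ consist of the $q(q-1)$ edges inside the copies that meet $\{u_1,\dots,u_q\}$. Every perfect matching has $q$ edges in $E'$, whereas $\lceil|E'|/q\rceil=q-1$. A matching obeying the constraint therefore has size at most
$$q^2-1=\frac{q^3-1}{q}-\Bigl(1-\frac1q\Bigr).$$
Taking $m$ disjoint copies of this graph, each with its own set $E'$, forces a loss of $m(1-1/q)$. Let $q\to\infty$. ∎

**Proof of Corollary 4.** We use repeated halving, in the spirit of Stromquist and Woodall [14].

If $I,J$ are independent in $H$, then $H[I\cup J]$ is bipartite, and it has maximum degree at most two because $H$ is claw-free. It is therefore the line graph of a disjoint union of paths and even cycles. In that bipartite graph, $(\mathbf 1_I+\mathbf 1_J)/2$ is a fractional matching.

Suppose a list of $2q$ independent sets contains $a_i$ elements of $V_i$, counted with multiplicity. Pair the sets, and apply Theorem 1 once to the disjoint union of the $q$ resulting bipartite graphs. We obtain $q$ independent sets whose counts satisfy $a_i'\ge\lfloor a_i/2\rfloor-1$, and hence
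$$a_i'+3\ge(a_i+3)/2 .$$
Starting with $2^s$ sets and iterating gives one independent set $S$ with $|S\cap V_i|\ge a_i/2^s-3$ for all $i$. This proves the claim for convex combinations with dyadic coefficients. The general case follows by taking limits, since there are finitely many independent sets. ∎

**Proof of Corollary 5.** (a) Apply Theorem 2 with $x\equiv1/n$ to the positive and negative parts of the coordinates of $h$, omitting those that vanish identically. There are at most $2m$ such functions $f$. By (1), (2) and (3),
$$\mathbb E\|h(M)-h(E)/n\|_1\le\mathbb E\sum_f\bigl(f(x)-f(M)\bigr)=\sum_e\bigl(x_e-\Pr(e\in M)\bigr)\|h(e)\|_1\le2m .$$
Extending $M$ to a perfect matching adds at most $n-|M|$ to the error, and $\mathbb E(n-|M|)\le2m$.

(b) The vector $x\equiv1/(2n-1)$ is the average of all perfect matchings. Apply Corollary 4 to the line graph, and extend the resulting matching to a perfect matching. The $m$ signed deviations sum to zero and each is at least $-3$. Their absolute values therefore sum to at most $6m$. ∎

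## 3. A complex of divisions

We now prove Theorem 2. We may assume that $x$ is positive on every edge and is *perfect*, meaning that $\sum_{e\ni v}x_e=1$ for all $v$.

To see this, add a disjoint copy of $(G,x)$ and join each vertex $v$ to its copy by an edge of value $1-\sum_{e\ni v}x_e$. Extend each $f_i$ by zero, and delete the edges of value zero. The new graph is bipartite. Conditions (2) and (3) say that the numbers $x_e-\Pr(e\in M)$ are nonnegative and sum to at most $m$, so all three conclusions survive restriction to the original edges.

The case $m=0$ is now the Birkhoff–von Neumann theorem, so assume $m\ge1$. Let $U,U'$ be the two sides of $G$. Put $n=|U|=|U'|=x(E)$ and $N=|E|$.

Fix a prime $p$. All chain complexes are over $\mathbb F=\mathbb F_p$, and tensor products carry the usual Koszul signs.

### Words and configurations

A *word* is a nonempty alternating string $a_0a_1\cdots a_h$ of zeros and ones. Its *degree* is $h$. Let $C$ be the chain complex whose basis is the set of words, with
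$$\partial(a_0\cdots a_h)=(a_1\cdots a_h)+(-1)^h(a_0\cdots a_{h-1})\qquad(h\ge1).$$
For $h\ge2$ we have $a_2\cdots a_h=a_0\cdots a_{h-2}$, which gives $\partial^2=0$. Each $C_h$ has dimension two, and each differential in positive degree has rank one. Thus the homology of $C$ is $\mathbb F$ in degree zero, generated by either one-letter word. In particular,
$$C/\langle(0)\rangle\ \text{ and }\ C/\langle(1)\rangle\ \text{ have zero homology.}\tag{3.1}$$

A *configuration* is an array $c=(c_{e,j})$ of words, indexed by $e\in E$ and $j\in\mathbb Z_p$. Configurations form a basis of $\bigotimes_{e\in E}C^{\otimes p}$. Informally, the word $(1)$ means that thief $j$ holds all of $e$, the word $(0)$ that he holds none of it, and a longer word that he holds alternate pieces.

We say that the end of $e$ in $U$ *sees* the first letter of $c_{e,j}$, and the end in $U'$ sees the last letter. Define
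$$\delta_{v,j}(c)=\sum_{e\ni v}(\text{the letter of }c_{e,j}\text{ seen by }v)-1,$$
$$\omega_j(c)=\sum_e\deg c_{e,j}+\sum_v|\delta_{v,j}(c)|,\qquad \omega(c)=\sum_j\omega_j(c).$$
We call $\omega(c)$ the *weight* of $c$. Finally, put $A_j(c)=\{e:c_{e,j}=(1)\}$.

**Lemma 6.** *The set $A_j(c)$ contains a matching of size at least $n-\omega_j(c)/2$.*

*Proof.* Write $A=A_j(c)$, $\delta_v=\delta_{v,j}(c)$ and $h=\sum_e\deg c_{e,j}$. In every word other than $(1)$, the first and last letters sum to at most the degree. Hence $\sum_v\delta_v\le2|A|+h-2n$.

The degree of $v$ in $A$ is at most $1+\delta_v$. Deleting at most $\max(\delta_v,0)$ edges at each $v$ therefore leaves a matching, of size at least
$$|A|-\tfrac12\sum_v(\delta_v+|\delta_v|)\ \ge\ n-\tfrac12\Bigl(h+\sum_v|\delta_v|\Bigr).\qquad∎$$

### Limiting the use of an edge

For a $p$-tuple of words, let $n_0$ and $n_1$ count the entries equal to the one-letter words $(0)$ and $(1)$. Neither count decreases on passing to a term of the boundary. For $k\in\mathbb Z$ we may therefore define the following subquotient complexes of $C^{\otimes p}$. In each, boundary terms outside the stated basis are discarded.

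| Complex | Basis: the tuples satisfying |
|---|---|
| $K^*(k)$ | $n_1\le k$ and $n_0\le p-k-1$ |
| $\widetilde K(k)$ | $n_1\le k$ and $n_0\le p-k$ |
| $K^1(k)$ | $n_1=k$ |
| $K^0(k)$ | $n_0=p-k$ |

Note that $K^*(k)=0$ unless $0\le k\le p-1$. Since $n_0+n_1\le p$, inclusion and projection of bases give exact sequences
$$\begin{aligned}
&0\to K^1(k)\to\widetilde K(k)\to K^*(k-1)\to0,\\
&0\to K^0(k)\to\widetilde K(k)\to K^*(k)\to0 .
\end{aligned}\tag{3.2}$$

For $a\in\{0,1\}$, the complex $K^a(k)$ is a direct sum, indexed by the set of positions occupied by $(a)$. Each summand is a tensor product, with the factor $\langle(a)\rangle$ in those positions and $C/\langle(a)\rangle$ in the others.

**Lemma 7.** *For $0\le k\le p-1$, the complex $K^*(k)$ is zero in degree zero. Its homology is $\mathbb F$ in degree one and zero in all other degrees.*

*Proof.* The first statement holds because $n_0+n_1\le p-1$.

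By (3.1) and the Künneth formula, $K^1(k)$ has zero homology for $k<p$, and $K^0(k)$ has zero homology for $k>0$. So (3.2) shows that $K^*(0),\dots,K^*(p-1)$ have the same homology.

As $K^*(-1)=0$, the first sequence shows that $\widetilde K(0)$ has zero homology. The complex $K^0(0)$ is $\mathbb F$ in degree zero. The second sequence now gives the result for $K^*(0)$. ∎

## 4. The vanishing estimate

For $k\in\mathbb Z^E$ and $w\in\{0,1,*\}^E$, put
$$X(k,w)=\bigotimes_{e\in E}K^{w_e}(k_e).$$
Call $e$ *free* if $w_e=*$, and let $z(w)$ be the number of free edges. We need only the case where all edges are free; the other cases serve the induction.

Deleting an end letter of a word lowers its degree by one and changes exactly one $\delta_{v,j}$ by $\pm1$. Thus every term of $\partial c$ has weight $\omega(c)$ or $\omega(c)-2$. Weight therefore filters our complexes. The associated graded differential $\partial_0$ consists of the terms that preserve weight, that is, those that increase the affected $|\delta_{v,j}|$.

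Write $H_{h,\omega}$ for $\partial_0$-homology in degree $h$ and weight $\omega$, and set
$$\mu(R)=\inf\{2h-\omega:H_{h,\omega}(R)\ne0\},\qquad \inf\varnothing=+\infty.$$
We use two standard facts.

* By the Künneth formula, $\mu(R\otimes R')\ge\mu(R)+\mu(R')$ when weights add.
* By long exact sequences, a common lower bound for $\mu$ on the successive quotients of a filtration, finite in each weight, is a lower bound on the whole complex.

Put
$$D_v(k)=\sum_{e\ni v}k_e-p .$$
Call a sign $\sigma\in\{+1,-1\}$ *safe at $v$* for $w$ if
$$\sigma\Bigl(\sum_{e\ni v}w'_e-1\Bigr)\le0$$
for every $w'\in\{0,1\}^E$ that agrees with $w$ on the non-free edges. Define
$$\phi_v(k,w)=\max\Bigl(\{-|D_v(k)|\}\cup\{\sigma D_v(k):\sigma\text{ is safe at }v\}\Bigr),\qquad\Phi(k,w)=\sum_v\phi_v(k,w).$$

These quantities have three properties.

* **(P1)** For fixed $w$, $\phi_v$ is a 1-Lipschitz function of $D_v$.
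* **(P2)** Replacing a $*$ in $w$ by $0$ or $1$ does not decrease $\Phi$, because safe signs remain safe.
* **(P3)** If $v$ meets at most one free edge, then $\phi_v=\sigma D_v$ for some safe sign $\sigma$. Indeed, $\sum_{e\ni v}w'_e-1$ then takes one value or two consecutive integer values, so a safe sign exists.

**Proposition 8.** *For all $k$ and $w$,*
$$\mu(X(k,w))\ge\Phi(k,w)-2z(w).$$

We begin with a calculation at one vertex for one thief.

**Lemma 9.** *Let $P,Q$ be disjoint finite sets and let $d\in\mathbb Z$. Let $R$ have as basis all subsets $S\subseteq P\cup Q$, including the empty set, with degree $|S|$ and the simplicial boundary. Give $S$ the weight $|S|+|\delta(S)|$, where*
$$\delta(S)=d+|S\cap P|-|S\cap Q| .$$
*If $\sigma\in\{\pm1\}$ and $\sigma\delta(P\cup Q)\le0$, then $\mu(R)\ge\sigma d$.*

*Proof.* Interchanging $P,Q$ and negating $d$ if necessary, assume $\sigma=1$. Then $d+|P|\le|Q|$. For a set with $\delta(S)\le0$, twice the degree minus the weight equals
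$$|S|+\delta(S)=d+2|S\cap P|\ge d.\tag{4.1}$$

The differential $\partial_0$ increases $|\delta|$ and changes $\delta$ by one. So the sets with $\delta<0$ span a $\partial_0$-subcomplex, and this subcomplex has $\mu\ge d$ by (4.1).

The quotient has as basis the sets with $\delta\ge0$, and its differential deletes only elements of $Q$. It splits according to $S\cap P$. Fix $S\cap P$ and put $b=d+|S\cap P|$, so that $b\le|Q|$. Up to a degree shift and signs, the corresponding summand is the augmented chain complex of the simplex on $Q$, restricted to subsets of size at most $b$.

This summand has no homology at subsets of size less than $b$. That is vacuous for $b\le0$. For $b>0$ it holds because $Q$ is nonempty, so the full augmented complex is exact. All homology of the quotient therefore lies where $\delta=0$, and (4.1) applies again. ∎

**Proof of Proposition 8.** We use induction on $z(w)$.

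**Base case: no free edges.** Call a pair $(e,j)$ *resting* if $c_{e,j}=(w_e)$, and *active* otherwise. The complex is a direct sum over the possible sets of resting pairs. Fix one summand.

Put $y_{e,j}=w_e$ for resting pairs and $y_{e,j}=1-w_e$ for active pairs. The definitions of $K^0$ and $K^1$ give $\sum_jy_{e,j}=k_e$. Hence the numbers $d_{v,j}=\sum_{e\ni v}y_{e,j}-1$ satisfy
$$\sum_jd_{v,j}=D_v(k).\tag{4.2}$$

The word at an active pair has a unique expression as a *core*, which begins and ends with $1-w_e$, together with an optional letter $w_e$ at each end. Every boundary term that is not discarded either deletes an optional letter or shortens a core. Filter by the total degree of the cores. In the associated graded complex only the deletions of optional letters remain, so that complex splits according to the cores. It suffices to bound $\mu$ with all cores fixed.

Fix an active pair with core $u$, and write $a=w_e$. The degree of $u$ is even, so the remaining part of $\partial$ is
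$$au\mapsto u,\qquad ua\mapsto-u,\qquad aua\mapsto ua+au .$$
In the basis $u,\ au,\ -ua,\ -aua$, this is the tensor product of two complexes $\mathbb F\xrightarrow{1}\mathbb F$, one for each end of $e$, shifted by $\deg u$.

Regroup all these two-term factors according to the vertex $v$ and the thief $j$. The factor $R_{v,j}$ obtained in this way has as basis the subsets $S$ of $P\cup Q$, where
$$P=\{e\ni v:(e,j)\text{ active},\ w_e=1\},\qquad Q=\{e\ni v:(e,j)\text{ active},\ w_e=0\}.$$
The set $S$ records which optional letters are present at $v$, and
$$\delta_{v,j}=d_{v,j}+|S\cap P|-|S\cap Q| .$$
So $R_{v,j}$ is the complex of Lemma 9.

The degree and weight of a configuration are the sums of the degrees and weights in these factors, each increased by the total degree of the cores. That common increase can only increase $2h-\omega$. Since weights add, $\partial_0$ is the tensor product differential formed from the weight-preserving differentials of the factors.

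By (P3), choose safe signs $\sigma_v$ with $\phi_v=\sigma_vD_v$. When $S=P\cup Q$, the vertex $v$ sees $w_e$ on every incident edge $e$, so $\delta_{v,j}=\sum_{e\ni v}w_e-1$. Lemma 9 therefore applies with the sign $\sigma_v$ for every $j$. By the Künneth formula and (4.2),
$$\mu\ \ge\ \sum_{v,j}\sigma_vd_{v,j}=\sum_v\sigma_vD_v(k)=\Phi(k,w).$$

**Inductive step.** Suppose $z=z(w)\ge1$. We first construct a finite sequence $k=k^{(0)},k^{(1)},\dots,k^{(T)}$, in which each step changes one free coordinate by $\pm1$, such that
$$\Phi(k^{(s)},w)\ge\Phi(k,w)-2\quad\text{for all }s,\qquad X(k^{(T)},w)=0.\tag{4.3}$$

Suppose first that some vertex $v$ meets exactly one free edge $e$. Choose $\sigma$ as in (P3), and repeatedly add $\sigma$ to $k_e$. After $s$ steps, $\phi_v$ has increased by at least $s$. By (P1), the term at the other end of $e$ has decreased by at most $s$. So $\Phi$ stays at least $\Phi(k,w)$.

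Otherwise the free edges contain a cycle, possibly of length two. Its length is even because $G$ is bipartite. Walk around it repeatedly, alternately adding $+1$ and $-1$ to the coordinates of the edges traversed. At every moment, $D_v$ differs from its initial value at no more than two vertices, and by one at each. So the inequality in (4.3) follows from (P1).

In both cases a free coordinate eventually leaves $\{0,\dots,p-1\}$, and then the complex is zero. This proves (4.3).

Now fix $h,\omega$ with $2h-\omega<\Phi(k,w)-2z$. Consider two consecutive vectors of the sequence. They are $k'$ and $k'-\mathbf 1_e$ in some order, where $e$ is free. For $a\in\{0,1\}$, let $w^a$ be obtained from $w$ by setting $w_e=a$. By induction, (P2) and (4.3),
$$\mu(X(k',w^a))\ge\Phi(k,w)-2-2(z-1)>2h-\omega .$$
Thus both $H_{h,\omega}$ and $H_{h-1,\omega}$ vanish for $X(k',w^0)$ and for $X(k',w^1)$.

Tensor the sequences (3.2) at $e$ with the factors at the other edges. This gives exact sequences with a common middle term:
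$$\begin{aligned}
&0\to X(k',w^1)\to\widetilde X\to X(k'-\mathbf 1_e,w)\to0,\\
&0\to X(k',w^0)\to\widetilde X\to X(k',w)\to0 .
\end{aligned}$$
The maps are inclusions and projections of sets of configurations. So these are also exact sequences of $\partial_0$-complexes in each weight. Their long exact sequences give
$$H_{h,\omega}(X(k'-\mathbf 1_e,w))\cong H_{h,\omega}(\widetilde X)\cong H_{h,\omega}(X(k',w)).$$
Applying this at every step yields $H_{h,\omega}(X(k,w))\cong H_{h,\omega}(X(k^{(T)},w))=0$, as required. ∎

## 5. Proof of Theorem 2

Set
$$k_e=\lceil px_e\rceil-1,\qquad X=\bigotimes_eK^*(k_e),\qquad r=m(p-1).$$
Then $0\le k_e\le p-1$ and $0<px_e-k_e\le1$. Since $x$ is perfect, $\sum_v|D_v(k)|\le2N$. Proposition 8 gives
$$\mu(X)\ge-4N.\tag{5.1}$$
By Lemma 7 and the Künneth formula, $X$ is zero below degree $N$, and its $\partial$-homology is $\mathbb F$ in degree $N$ and zero elsewhere.

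Let $Y\subseteq X$ be the $\partial$-subcomplex spanned by the configurations of weight at most $2r+6N$. If $\omega>2r+6N$ and $h\le N+r$, then $2h-\omega<-4N$, so $H_{h,\omega}(X)=0$ by (5.1). The weight filtration of $X/Y$ is bounded below and exhaustive. Hence $H_h(X/Y)=0$ for $h\le N+r$, and the long exact sequence gives
$$H_N(Y)\cong\mathbb F,\qquad H_h(Y)=0\quad(N<h<N+r).\tag{5.2}$$

**Lemma 10.** *Some configuration $c$ in the basis of $Y$ satisfies $f_i(A_j(c))<f_i(x)$ for all $i$ and $j$.*

*Proof.* Suppose not. Then every basis configuration $c$ of $Y$ has a nonempty label
$$\lambda(c)=\{(i,j)\in[m]\times\mathbb Z_p:\ f_i(A_j(c))\ge f_i(x)\}.$$
Each edge $e$ lies in at most $k_e$ of the sets $A_j(c)$. As $f_i$ is nonnegative and not identically zero,
$$\sum_jf_i(A_j(c))\le\sum_ef_i(e)k_e<pf_i(x).$$
So $\lambda(c)$ contains no full row $\{i\}\times\mathbb Z_p$. Moreover, if $c'$ is a term of $\partial c$, then $A_j(c')\supseteq A_j(c)$ for all $j$, and hence
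$$\lambda(c')\supseteq\lambda(c).\tag{5.3}$$

Let $\Lambda$ be the poset of nonempty subsets of $[m]\times\mathbb Z_p$ containing no full row. Let $B$ be the simplicial chain complex of its order complex. Members of $\Lambda$ have sizes between $1$ and $r$, so $B_s=0$ for $s\ge r$.

*The group action.* Let $g$ shift the thieves cyclically. As $p$ is prime, $\langle g\rangle$ acts freely on $\Lambda$. It also acts freely on chains in $\Lambda$, since the members of a chain have distinct sizes. So each $B_s$ is a free $\mathbb F[\mathbb Z_p]$-module.

With Koszul signs, $g$ also acts on $Y$ as a chain map with $g^p=1$, permuting the configurations up to sign. The labelling is equivariant, so every orbit of configurations has size $p$.

Let $\varepsilon:Y_N\to H_N(Y)\cong\mathbb F$ be the quotient map. The element $g$ acts on this one-dimensional space by a scalar whose $p$-th power is $1$. That scalar is $1$, so $\varepsilon g=\varepsilon$.

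*An equivariant chain map.* For a configuration $c$, let $\Gamma(c)$ be the order complex of $\{T\in\Lambda:T\supseteq\lambda(c)\}$. It is a cone with apex $\lambda(c)$. We construct an equivariant chain map $\psi:Y_{N+s}\to B_s$ with $\psi(c)$ supported on $\Gamma(c)$.

In degree $N$, put $\psi(c)=\varepsilon(c)[\lambda(c)]$. In each higher degree, take one configuration $c$ from each orbit. By (5.3), $\psi(\partial c)$ is supported on $\Gamma(c)$. It is a reduced cycle; for $s=1$ this follows from $\varepsilon\partial=0$. Choose $\psi(c)$ in the cone $\Gamma(c)$ with boundary $\psi(\partial c)$, and extend equivariantly.

*The contradiction.* Put $\tau_s=g-1$ for odd $s$, and $\tau_s=1+g+\dots+g^{p-1}$ for even $s$. Then $\tau_s\tau_{s-1}=0$. On a free $\mathbb F[\mathbb Z_p]$-module we have $\ker\tau_s=\operatorname{im}\tau_{s-1}$.

Choose $\eta_0\in Y_N$ with $\varepsilon(\eta_0)=1$. By $\varepsilon g=\varepsilon$ and (5.2), we can successively choose $\eta_s\in Y_{N+s}$ with
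$$\partial\eta_s=\tau_s\eta_{s-1}\qquad(1\le s\le r).$$
Put $\zeta_s=\psi(\eta_s)$. We claim that there are $b_s\in B_s$ with
$$\zeta_s=\tau_sb_s+\partial b_{s+1}\qquad(s=r,r-1,\dots,0).$$
For $s=r$ all terms are zero. If the identity holds for some $s\ge1$, taking boundaries gives $\tau_s(\zeta_{s-1}-\partial b_s)=0$. Freeness then supplies $b_{s-1}$.

Finally, compare the sums of coefficients in $\zeta_0=\tau_0b_0+\partial b_1$. On the left the sum is $\varepsilon(\eta_0)=1$. On the right it is $0$ in $\mathbb F_p$. This is a contradiction. ∎

Take $c$ from Lemma 10. By Lemma 6 there are matchings $M_j\subseteq A_j(c)$ with
$$\sum_j|M_j|\ge pn-\frac{\omega(c)}2\ge pn-m(p-1)-3N .$$
Choose $j$ uniformly at random and put $M=M_j$. Then $f_i(M)<f_i(x)$ for every $i$, and
$$\Pr(e\in M)\le\frac{k_e}p\le x_e,\qquad \mathbb E|M|\ge n-m-\frac{3N}{p}.$$

For every prime $p$, this is a probability distribution on the same finite set, namely the matchings satisfying all the strict inequalities $f_i(M)<f_i(x)$. As $p\to\infty$, a subsequence of these distributions converges. Its limit satisfies (1), (2) and (3). This proves Theorem 2, and with it Theorem 1 and Corollaries 3–5. ∎
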